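# Complete localization of interacting particles in one dimension, and localization with Coulomb interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any finite number of quantum particles in a one-dimensional random potential are localized at all energies, for every disorder strength and every interaction strength. This was previously known only for strong disorder or weak interaction. The pair interaction may decay like any negative power of the distance. In higher dimensions we prove localization at strong disorder for the same interactions, which include the Coulomb interaction. For exponentially decaying interactions, the eigenfunction correlators decay exponentially in the symmetrized distance. The last two results answer questions of Aizenman and Warzel. The single-site distribution is only assumed to have a bounded, compactly supported density.

## 1. Introduction

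### 1.1 Model and results

A *configuration* of $N$ particles is a point $x=(x_1,\dots,x_N)\in(\mathbb Z^d)^N=\mathbb Z^{dN}$. Points of $\mathbb Z^d$ are called *sites*. We write $|\cdot|$ for the maximum norm, and $x\sim y$ for nearest neighbours in $\mathbb Z^{dN}$. The $N$-particle Anderson Hamiltonian on $\ell^2(\mathbb Z^{dN})$ is

$$
(H\psi)(x)=-t\sum_{y\sim x}\psi(y)+\Big(\sum_{j}V(x_j)+\sum_{i<j}w(x_i,x_j)\Big)\psi(x).
$$

We normalize $0<t\le1$ and make two standing assumptions.

**(V)** The variables $V(a)$, $a\in\mathbb Z^d$, are independent, with a common bounded density $\rho$ supported in an interval $[-M,M]$.

**(W)** The function $w$ is real and symmetric, and $|w(a,a')|\le w_0(1+|a-a'|)^{-p}$ for some $w_0<\infty$ and $p>0$.

We say that $w$ *decays exponentially* if $|w(a,a')|\le w_0e^{-p|a-a'|}$.

A *box* is a product of finite intervals. For $D\subset\mathbb Z^{dN}$, let $H_D$ be the restriction $1_DH1_D$ to $\ell^2(D)$. The eigenfunction correlator and the symmetrized distance are

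$$
Q_D(x,y)=\sup_{\|F\|_\infty\le1}|\langle\delta_x,F(H_D)\delta_y\rangle|,\qquad
d_S(x,y)=\min_{\pi\in S_N}\max_j|x_j-y_{\pi(j)}|,
$$

where $F$ ranges over Borel functions.

**Definition.** $H$ is *completely localized with exponent* $\gamma\in(0,1]$ if there are $C,c>0$ with the following properties.

1. If $\Lambda$ is a box or $\Lambda=\mathbb Z^{dN}$, then for all $x,y\in\Lambda$,
$$
\mathbb E\,Q_\Lambda(x,y)\le C\exp\big(-c\,d_S(x,y)^\gamma\big).\tag{1.1}
$$
2. Almost surely $H$ has pure point spectrum, and every eigenfunction $\psi$ satisfies
$$
|\psi(y)|\le C_\psi\exp\Big(-c\,|y|\,\big(\log(2+|y|)\big)^{-2(1-\gamma)/\gamma}\Big).\tag{1.2}
$$

For $\gamma=1$ both bounds are exponential. For every $\gamma$, (1.1) implies strong dynamical localization: $\mathbb E\sup_{\tau}\sum_y|y|^q|\langle\delta_y,e^{-\mathrm i\tau H}\delta_x\rangle|^2<\infty$ for all $q\ge0$.

**Theorem A.** *Let $d=1$. For every $N$, every $t$, and all $\rho,w$ satisfying* (V) *and* (W), *the operator $H$ is completely localized with an exponent $\gamma=\gamma(N,p)$. If $w$ decays exponentially, then $\gamma=1$.*

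**Theorem B.** *Fix $d,N,\rho,w_0,p$. In each of the following cases $H$ is completely localized with an exponent $\gamma=\gamma(d,N,p)$, and with $\gamma=1$ if $w$ decays exponentially.*

*(a) Strong disorder: $t$ is sufficiently small.*

*(b) Weak interaction: the one-particle operator satisfies the exponential fractional-moment bound at all energies (property $\mathrm{Loc}(1,1)$ in §2), and $\sup|w|$ is sufficiently small.*

Theorem A has no small parameter. For example, $\rho$ may be uniform on an arbitrarily short interval, while $w$ is arbitrarily large and of either sign.

The threshold in Theorem B(a) depends on $w$ only through its assumed decay bound. Dividing by $\lambda$, it therefore covers the usual model with $t=1$, potential $\lambda V$, and $\lambda$ large. The Coulomb interaction, with any finite on-site value, is the case $p=1$.

The conclusions pass by restriction to bosons and fermions, with or without spin. Theorem A thus covers each finite-particle sector of the disordered Hubbard chain. Through the Jordan–Wigner transformation it also covers each finite-magnon sector of the random-field XXZ chain, at every anisotropy.

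### 1.2 Previous results

**One dimension.** For $N=1$, Theorem A is classical [KS]. The effect of interaction on two particles in a weakly disordered chain has been studied in physics since Shepelyansky [Sh] and Imry [I] predicted coherent propagation of pairs far beyond the one-particle localization length.

Multi-particle localization at strong disorder was proved by Chulaevsky and Suhov [CS1] and by Aizenman and Warzel [AW1]; see also [KN]. At a given weak disorder in $d=1$, the known results [AW1, E] require the interaction to lie below a threshold depending on the disorder and on $N$. To our knowledge, Theorem A is new even for two particles with an on-site interaction.

The recent all-disorder theorems for power-law hopping on $\mathbb Z$ [JS] and for the Anderson model on $\mathbb Z^2$ [O] concern one particle. They have an independent random variable at each point of configuration space, which is not the case here.

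**Long-range interaction.** Chulaevsky [C1] and Chulaevsky and Suhov [CS2] treated interactions with stretched-exponential decay at strong disorder. Fauser and Warzel [FW] treated power laws, in the continuum and at low energy, under the condition $N<(p+8d)/(48d)$. For two particles this requires $p>88d$. The Coulomb case is listed as a remaining challenge in [AW2]. We allow every $p>0$ and every $N$.

**Symmetrized distance.** The exponential bounds of [AW1] use the Hausdorff distance between the sets $\{x_j\}$ and $\{y_j\}$. They do not exclude tunnelling from $(a,a,a')$ to $(a,a',a')$ over arbitrarily large distances. Exponential decay in $d_S$ is expected but left open in [AW1].

Decay in $d_S$ was obtained in [C1] under a regularity hypothesis on conditional sample means. Stretched-exponential decay of correlators in $d_S$ was obtained in [CS2] for smooth densities bounded below. We obtain exponential decay for every density satisfying (V).

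**Limitations.** Our constants depend on $N$, so the theorems say nothing about positive particle density. For low-energy results uniform in the particle number, see [BW, EK]. We obtain no useful estimate of the localization length. For $\gamma<1$ the bound (1.2) misses exponential decay by a logarithm, a loss which [C1, CS2] avoid for their faster-decaying interactions.

### 1.3 Method

We use fractional moments [AM] and induction on $N$ [CS1, AW1]. If fewer than $N$ particles are localized, then $N$ particles can travel only as a single cluster (§3). For power-law interactions we prove this by showing that a travelling particle keeps meeting fresh random variables, so that resonances cannot follow it far.

A rescaling inequality of the type used in [ASFH, AW1] reduces localization to an estimate at one scale (§4). In one dimension we remove all volume factors from this inequality. It then suffices to show that the Green function tends to zero, at any rate.

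That is the main new step (§5). Setting $V(a)=\infty$ creates a wall that no particle can cross. Although $V(a)$ is bounded, we can reach this wall by analytic continuation in $V(a)$, applied to one increment of a bounded martingale. The use of barriers goes back to Simon and Spencer [SS]. Playing fluctuations against an a priori bound is in the spirit of Schenker [Sch].

Section 6 converts Green function bounds into (1.1) and (1.2), using a two-volume eigenvalue estimate valid for every bounded density. Section 7 completes the induction.

## 2. Preliminaries

Throughout, $s=1/4$, and we freely use $(\alpha+\beta)^s\le\alpha^s+\beta^s$ for $\alpha,\beta\ge0$. Put
$$B_\ell(x)=\{z:|z-x|\le\ell\},\qquad \operatorname{diam}x=\max_{i,j}|x_i-x_j|.$$

Constants $C,c>0$ may change from line to line. They, and thresholds such as "$r$ large", depend only on $d,N,\rho,w_0,p$ and on the constants in the hypotheses of the statement being proved. They have no other dependence on $t$ or $w$, and none on the energy or the volume.

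Let $D$ be finite and $E\in\mathbb R$. Then $\det(H_D-E)$ is a polynomial in $V$ which is nonzero when $V$ is a large constant. Hence $G_D=G_D(E)=(H_D-E)^{-1}$ exists almost surely. It is real and symmetric.

For $D\subset\Lambda$, let $\partial_\Lambda D$ be the set of pairs $(u,u')$ with $u\in D$, $u'\in\Lambda\setminus D$ and $u\sim u'$. If $(H_\Lambda-E)\psi=0$ on $D$ and $G_D$ exists, then

$$
\psi(x)=t\sum_{(u,u')\in\partial_\Lambda D}G_D(x,u)\psi(u'),\qquad x\in D.\tag{2.1}
$$

This applies to eigenfunctions, and to $\psi=G_\Lambda(\cdot,y)$ with $y\notin D$.

For a Hermitian matrix $S$, Boole's identity [B] states that the set $\{v\in\mathbb R:|\langle\psi,(S+v)^{-1}\psi\rangle|>\lambda\}$ has Lebesgue measure $2\|\psi\|^2/\lambda$. Polarization gives, for $0<\sigma<1$,

$$
\int_{-M}^M|\langle\chi,(S+v)^{-1}\psi\rangle|^\sigma\,dv\le C_\sigma\|\chi\|^\sigma\|\psi\|^\sigma,\tag{2.2}
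$$

with $C_\sigma$ independent of $S$ and of its size. Let $n_a$ denote multiplication by the number of particles at the site $a$. The following a priori bound is from [AW1, AW2].

**Lemma 2.1.** *Let $0<\sigma<1$ and let $D$ be finite.*

*(a) If $x\in D$ has a particle at $a$ and $y\in D$ has a particle at $a'$, then*
$$\mathbb E\big[|G_D(x,y)|^\sigma\,\big|\,V\text{ outside }\{a,a'\}\big]\le C_\sigma.$$

*(b) If every configuration in $D$ has a particle in $Z\subset\mathbb Z^d$, then*
$$\mathbb E\big[\|G_D\|^\sigma\,\big|\,V\text{ outside }Z\big]\le C_\sigma|D|^2.$$

*The same holds if the interaction is replaced by any deterministic real potential on $D$.*

*Proof.* If $a=a'$, put $v=V(a)$ and $n=n_a$. Otherwise write $V(a)=v+v'$ and $V(a')=v-v'$, and put $n=n_a+n_{a'}$. In both cases $H_D-vn$ does not depend on $v$, and $x,y\in\{n\ge1\}$.

By the Schur complement formula, the block of $G_D$ on $\{n\ge1\}$ equals $n^{-1/2}(S+v)^{-1}n^{-1/2}$, where $S$ is Hermitian and independent of $v$. Bound the densities by $\|\rho\|_\infty$, note that $|v|,|v'|\le M$, and apply (2.2). This proves (a). Part (b) follows from $\|G_D\|\le\sum_{x,y}|G_D(x,y)|$. ∎

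We record three consequences. First, by Cauchy–Schwarz, for every event $\mathcal A$,

$$
\mathbb E\big[|G_D(x,y)|^s1_{\mathcal A}\big]\le C\,\mathbb P(\mathcal A)^{1/2}.\tag{2.3}
$$

Second, Hölder's inequality gives $\mathbb E\,\alpha^s\beta^s\le(\mathbb E\alpha^s\;\mathbb E\alpha^{2s}\;\mathbb E\beta^{3s})^{1/3}$. So (2.1) yields, for $x\in D$ and $y\in\Lambda\setminus D$,

$$
\mathbb E|G_\Lambda(x,y)|^s\le C\sum_{(u,u')\in\partial_\Lambda D}\big(\mathbb E|G_D(x,u)|^s\big)^{1/3}.\tag{2.4}
$$

Third, let $H^0$ differ from $H$ by a deterministic potential bounded by $\eta$ on $D$, and let $G^0_D$ be its resolvent. The resolvent identity and Lemma 2.1(b) give

$$
\mathbb E\|G_D-G_D^0\|^s\le C\eta^s|D|^2.\tag{2.5}
$$

The induction involves two properties. Each is required for all boxes $\Lambda\subset\mathbb Z^{dN}$, all $x,y\in\Lambda$ and all $E\in\mathbb R$, with common constants:

$$
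\begin{aligned}
\mathrm{Loc}(N,\gamma):&\quad \mathbb E|G_\Lambda(x,y)|^s\le Ce^{-c|x-y|^\gamma};\\
\mathrm{Split}(N,\gamma):&\quad \mathbb E|G_\Lambda(x,y)|^s\le f\big(\min\{|x-y|,\operatorname{diam}x\}\big),\quad\text{where } f(r)=Ce^{-cr^\gamma}.
\end{aligned}
$$

By symmetry, $\operatorname{diam}x$ may be replaced by $\operatorname{diam}y$. One-particle configurations have diameter zero, so $\mathrm{Split}(1,1)$ holds by Lemma 2.1.

## 3. Configurations of large diameter

**Proposition 3.1.** *Let $N\ge2$, and assume $\mathrm{Loc}(n,\gamma)$ for all $n<N$. Then $\mathrm{Split}(N,\delta\gamma)$ holds with $\delta=\min\{\frac14,\frac{p}{96dN}\}$. If $w$ decays exponentially, then $\mathrm{Split}(N,\gamma)$ holds.*

*Proof.* Let $r=\min\{|x-y|,\operatorname{diam}x\}$. By Lemma 2.1 we may assume that $r$ is large.

**Step 1: the decoupled system.** Join $i$ and $j$ when $|x_i-x_j|<r/N$. This graph is disconnected because $\operatorname{diam}x\ge r$. So the particles split into two nonempty groups at distance at least $r/N$.

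Let $\mathcal B=\Lambda\cap B_{r/(4N)}(x)$, and note that $y\notin\mathcal B$. Within $\mathcal B$, the sets of sites accessible to the two groups are at distance at least $r/(2N)$. Let $H^0$ be $H$ with the interaction between the groups removed, and let $\eta$ be the maximum modulus of the removed potential on $\mathcal B$.

We claim that for every box $B\subset\mathcal B$ and all $z,u\in B$,

$$
\mathbb E|G^0_B(z,u)|^s\le C|B|e^{-c|z-u|^\gamma}.\tag{3.1}
$$

Write $B=B^1\times B^2$, $z=(z^1,z^2)$ and $u=(u^1,u^2)$ according to the groups, labelled so that $|z-u|=|z^1-u^1|$. If $(\mu_k,\phi_k)$ are real orthonormal eigenpairs of $H_{B^2}$, then

$$
G_B^0(z,u;E)=\sum_k\phi_k(z^2)\phi_k(u^2)\,G_{B^1}(z^1,u^1;E-\mu_k).
$$

The operators $H_{B^1}$ and $H_{B^2}$ are independent. Condition on $H_{B^2}$ and apply the hypothesis at each energy $E-\mu_k$. This proves (3.1).

If $w$ decays exponentially, then $\eta\le Ce^{-cr}$. In that case (3.1), (2.5) and (2.4), with $B=D=\mathcal B$, give $\mathbb E|G_\Lambda(x,y)|^s\le Ce^{-cr^\gamma}$, as required.

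In the general case we have only $\eta\le Cr^{-p}$. Put

$$
A=24dN,\qquad\ell=\lfloor r^\delta\rfloor,\qquad\Gamma=\Lambda\cap B_{12N\ell^3}(x),\qquad B(z)=\Lambda\cap B_\ell(z).
$$

For large $r$, our choice of $\delta$ ensures that $\eta\le\ell^{-3A}$ and that $B(z)\subset\mathcal B$ for all $z\in\Gamma$.

Let $\mathcal A_1$ be the event that $|G^0_{B(z)}(z,u)|\le\ell^{-A}$ for all $z\in\Gamma$ and all $u\in B(z)$ with $|u-z|=\ell$. By (3.1) and a union bound, $\mathbb P(\mathcal A_1^c)\le Ce^{-c\ell^\gamma}$.

**Step 2: some shell is free of resonances.** The function

$$
\varphi(z)=\max_j\operatorname{dist}\big(z_j,\{x_1,\dots,x_N\}\big)
$$

is 1-Lipschitz. For $0\le k\le\ell$, put $R_k=5k\ell^2$ and

$$
\Gamma_k=\{z\in\Gamma:|\varphi(z)-R_k|\le2\ell^2\},\qquad
Z_k=\{a\in\mathbb Z^d:\operatorname{dist}(a,\{x_1,\dots,x_N\})\le R_k+2\ell^2+\ell\}.
$$

For $k\ge1$, let $\mathcal R_k$ be the event that $\|G^0_{B(z)}\|>\ell^A$ for some $z\in\Gamma_k$. This event is determined by $V$ on $Z_k$.

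If $z\in\Gamma_k$ and $u\in B(z)$, then
$$\varphi(u)\ge R_k-2\ell^2-\ell>R_{k-1}+2\ell^2+\ell.$$
So $u$ has a particle outside $Z_{k-1}$. Lemma 2.1(b) and Markov's inequality give

$$
\mathbb P(\mathcal R_k\mid V\text{ on }Z_{k-1})\le C\ell^{3dN}\ell^{2dN}\ell^{-A/4}\le\tfrac12 .
$$

The events $\mathcal R_1,\dots,\mathcal R_{k-1}$ are determined by $V$ on $Z_{k-1}$. Hence the event $\mathcal A_2$ that at least one $\mathcal R_k$ fails satisfies $\mathbb P(\mathcal A_2^c)\le2^{-\ell}$.

**Step 3: crossing that shell.** On $\mathcal A_1\cap\mathcal A_2$, choose $k$ such that $\mathcal R_k$ fails. For $z\in\Gamma_k$, a Neumann series gives $\|G_{B(z)}-G^0_{B(z)}\|\le2\ell^{-A}$. Therefore

$$
\sum_{(u,u')\in\partial_\Lambda B(z)}|G_{B(z)}(z,u)|\le C\ell^{dN-A}\le\tfrac12 .
$$

By (2.1), the function $\psi=G_\Lambda(\cdot,y)$ satisfies

$$
|\psi(z)|\le\tfrac12\max_{\Lambda\cap B_{\ell+1}(z)}|\psi|,\qquad z\in\Gamma_k.\tag{3.2}
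$$

Let $D_k$ be the connected component of $x$ in $\{z\in\Lambda:\varphi(z)<R_k\}$. Along a path in $D_k$, each scalar coordinate moves by unit steps inside a union of $N$ intervals, each containing fewer than $2R_k$ integers. Hence $|z-x|<2NR_k\le10N\ell^3$ on $D_k$. In particular $y\notin D_k$.

If $(u,u')\in\partial_\Lambda D_k$, then $\varphi(u')=R_k$ and $|u'-x|\le10N\ell^3$. Since $\ell(\ell+1)\le2\ell^2$, we can iterate (3.2) $\ell$ times from $u'$ without leaving $\Gamma_k$. Thus $|\psi(u')|\le2^{-\ell}\max_\Gamma|\psi|$.

Apply (2.1) to $D_k$ and sum over the possible values of $k$. On $\mathcal A_1\cap\mathcal A_2$ we obtain

$$
|G_\Lambda(x,y)|\le2^{-\ell}\sum_{k=1}^\ell\ \sum_{(u,u')\in\partial_\Lambda D_k}\ \sum_{z\in\Gamma}|G_{D_k}(x,u)|\,|G_\Lambda(z,y)|.
$$

All index sets here are deterministic and have at most $C\ell^C$ elements. By Cauchy–Schwarz and Lemma 2.1, the right side has $s$-th moment at most $C\ell^C2^{-s\ell}$. Using (2.3) on the complementary event, we conclude that

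$$
\mathbb E|G_\Lambda(x,y)|^s\le Ce^{-c\ell^\gamma}\le Ce^{-cr^{\delta\gamma}}.\qquad∎
$$

## 4. Rescaling

In this section we assume $\mathrm{Split}(N,\gamma)$, with its function $f$. For an integer $L\ge1$, call a pair $(x,y)$ *$L$-separated* if

$$
|x-y|\ge L/2\quad\text{and}\quad\max_{i,j}|x_i-y_j|\ge L.
$$

Both conditions hold when $|x-y|\ge L$. Let $b(L)$ be the supremum of $\mathbb E|G_\Lambda(x,y)|^s$ over all boxes $\Lambda$, all energies, and all $L$-separated pairs in $\Lambda$.

**Lemma 4.1.** *There is a constant $C_1$ such that*

$$
b(2L+2)\le\max\{f(L/2),\ C_1L^{2dN}b(L)^2\}.\tag{4.1}
$$

*If $d=1$, then also*

$$
b(2L+2)\le\max\{f(L/2),\ C_1b(L)^{3/2}\}.\tag{4.2}
$$

*Proof.* Let $(x,y)$ be $(2L+2)$-separated. If $x$ or $y$ has diameter at least $L/2$, then Split gives the bound $f(L/2)$.

Otherwise choose a site $a$ occupied in $x$ and a site $a'$ occupied in $y$ with $|a-a'|\ge2L+2$. Let $X\ni x$ be the box of configurations in $\Lambda$ with all particles within distance $L$ of $a$. Define $Y\ni y$ in the same way from $a'$. Then $G_X$ and $G_Y$ depend on $V$ in two disjoint cubes.

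If $(u,u')\in\partial_\Lambda X$, then $u'$ has a particle at distance exactly $L+1$ from $a$. That particle lies outside both cubes, so in particular $u'\notin Y$. The analogous statement holds for $Y$. Two applications of (2.1) give

$$
G_\Lambda(x,y)=t^2\sum_{(u,u')\in\partial_\Lambda X}\ \sum_{(z,z')\in\partial_\Lambda Y}G_X(x,u)\,G_\Lambda(u',z')\,G_Y(z,y).
$$

In each term, average first over the potential at the outlying particles of $u'$ and $z'$, using Lemma 2.1(a). By independence,

$$
\mathbb E|G_\Lambda(x,y)|^s\le C\,\Sigma_X\Sigma_Y,\qquad\Sigma_X=\sum_{(u,u')\in\partial_\Lambda X}\mathbb E|G_X(x,u)|^s,
$$

with $\Sigma_Y$ defined likewise.

Each $u$ in this sum has a particle $u_j$ with $|u_j-a|=L$, and then $|u_j-x_j|>L/2$. So $(x,u)$ is $L$-separated, and $\Sigma_X\le CL^{dN}b(L)$. The same holds for $\Sigma_Y$, which proves (4.1).

Moreover $\operatorname{diam}u\le2L<4|x-u|$, so each term of $\Sigma_X$ is also at most $f(\frac14\operatorname{diam}u)$. When $d=1$, the configuration $u$ has a particle at one of the two sites $a\pm L$. At most $2N(2k+1)^{N-1}$ such configurations have diameter $k$. Therefore

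$$
\Sigma_X\le C\,b(L)^{3/4}\sum_{k\ge0}(2k+1)^{N-1}f(k/4)^{1/4}\le C\,b(L)^{3/4}.
$$

This proves (4.2). ∎

Put $C_2=4^{2dN}C_1$ and $\beta(L)=C_2L^{2dN}b(L)$.

**Proposition 4.2.**

*(a) There is a constant $L_*$ with the following property. If $\beta(L_0)\le\frac12$ for some $L_0\ge L_*$, then $\mathrm{Loc}(N,\gamma)$ holds, with constants that depend also on $L_0$.*

*(b) If $d=1$ and $b(L)\to0$ as $L\to\infty$, then $\mathrm{Loc}(N,\gamma)$ holds.*

*Proof.* Let $g(L)=C_2(4L)^{2dN}f(L/2)$. Since $2L+2\le4L$, (4.1) gives

$$
\beta(2L+2)\le\max\{g(L),\beta(L)^2\}.
$$

Choose $L_*$ and $c_*>0$ such that $g(L)\le e^{-c_*(2L+4)^\gamma}$ for $L\ge L_*$.

(a) Let $L_{k+1}=2L_k+2$, so that $L_k+2$ doubles at each step. Put $\mu=\min\{c_*,(L_0+2)^{-\gamma}\log2\}$. Since $2^\gamma\le2$, induction on $k$ gives
$$\beta(L_k)\le e^{-\mu(L_k+2)^\gamma}.$$
Apply this with $L_k\le|x-y|<L_{k+1}$. For $|x-y|<L_0$, use Lemma 2.1.

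(b) For all large $L$ we have $C_2b(L)^{1/2}\le\frac12$. Then (4.2) gives
$$\beta(2L+2)\le\max\{g(L),\tfrac12\beta(L)\}.$$
Since $g(L)\to0$, it follows that $\beta$ tends to zero along the iterates of $L\mapsto2L+2$. So (a) applies. ∎

## 5. The wall argument in one dimension

**Proposition 5.1.** *Let $d=1$ and assume $\mathrm{Split}(N,\gamma)$. Let $\Lambda$ be a box, $E\in\mathbb R$ and $x,y\in\Lambda$. Suppose there are $m\ge3$ sites $a$ with $\max_jx_j<a<\min_jy_j$. Then*

$$
\mathbb E|G_\Lambda(x,y)|^s\le C(\log m)^{-1/256}.\tag{5.1}
$$

*Consequently $b(L)\to0$ as $L\to\infty$.*

*Proof.* Let $\mathcal F_a$ be the $\sigma$-algebra generated by the variables $V(a')$, $a'\le a$.

**Step 1: choice of a site.** The random variable
$$\Phi=\exp\big(\mathrm i\,G_\Lambda(x,x)\big)$$
has modulus one. The increments of the martingale $\mathbb E[\Phi|\mathcal F_a]$ are orthogonal, so their second moments sum to at most one. We can therefore fix a nonrandom site $a$, among the $m$ given sites, such that

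$$
\mathbb E\,\big|\mathbb E[\Phi|\mathcal F_a]-\mathbb E[\Phi|\mathcal F_{a-1}]\big|^2\le1/m.\tag{5.2}
$$

**Step 2: the wall.** Write $v=V(a)$, and let $W$ be the set of configurations in $\Lambda$ with a particle at $a$. Let $\Lambda^-\ni x$ be the box of configurations in $\Lambda$ with all particles to the left of $a$. Let $\Lambda^+\ni y$ be the box with all particles to the right of $a$. A path in $\Lambda$ can leave $\Lambda^\pm$ only by entering $W$.

Put $T=1_WH1_{\Lambda\setminus W}$, and regard $n_a\ge1$ as an operator on $\ell^2(W)$. Define

$$
\psi=n_a^{-1/2}TG_{\Lambda^-}\delta_x,\qquad\chi=n_a^{-1/2}TG_{\Lambda^+}\delta_y,
$$

$$
S=n_a^{-1/2}\big(H_W-vn_a-E-TG_{\Lambda\setminus W}T^*\big)n_a^{-1/2}.
$$

The matrix $S$ is real and symmetric. The Schur complement formula gives

$$
G_\Lambda(x,x)=G_{\Lambda^-}(x,x)+\langle\psi,(S+v)^{-1}\psi\rangle,\qquad
G_\Lambda(x,y)=\langle\chi,(S+v)^{-1}\psi\rangle.\tag{5.3}
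$$

None of $S,\psi,\chi$ depends on $v$. Moreover, $\psi$ and $G_{\Lambda^-}(x,x)$ are $\mathcal F_{a-1}$-measurable.

The wall may contain arbitrarily many configurations. Nevertheless,

$$
\mathbb E\|\psi\|^s\le C,\qquad\mathbb E\|\chi\|^s\le C.\tag{5.4}
$$

Indeed, $\|\psi\|\le2N\sum_u|G_{\Lambda^-}(x,u)|$, where $u$ ranges over the configurations in $\Lambda^-$ with a particle at $a-1$. By Split,
$$\mathbb E|G_{\Lambda^-}(x,u)|^s\le f(|x-u|)+f(\operatorname{diam}u).$$
The first term is summable over all $u\in\mathbb Z^N$. The second is summable over all $u$ with a particle at a prescribed site. The argument for $\chi$ is the same.

**Step 3: analytic continuation in $v$.** Fix the potential to the left of $a$, outside a null set, and let $\mathbb E_>$ denote the average over the potential to the right of $a$. For $\operatorname{Im}v<0$ put

$$
h(v)=e^{\mathrm iG_{\Lambda^-}(x,x)}\ \mathbb E_>\exp\big(\mathrm i\langle\psi,(S+v)^{-1}\psi\rangle\big).
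$$

In this half-plane $\operatorname{Im}\langle\psi,(S+v)^{-1}\psi\rangle\ge0$. So $h$ is analytic there and $|h|\le1$. By Fubini's theorem and dominated convergence, its boundary value at almost every real $v$ is given by the same formula.

By (5.3), $\mathbb E[\Phi|\mathcal F_a]=h(V(a))$ and $\mathbb E[\Phi|\mathcal F_{a-1}]=h_0$, where $h_0=\int h\rho\,dv$. Define the $\mathcal F_{a-1}$-measurable variable $\varepsilon\in[0,1]$ by
$$\varepsilon^2=\int|h-h_0|^2\rho\,dv.$$
Then (5.2) says that $\mathbb E\varepsilon^2\le1/m$.

By Chebyshev's inequality, the set $J=\{v\in[-M,M]:|h(v)-h_0|\le2\varepsilon\}$ has $\rho$-measure at least $3/4$. Its Lebesgue measure is therefore at least $3/(4\|\rho\|_\infty)$. For $\tau\ge1$, its harmonic measure seen from $-\mathrm i\tau$ satisfies

$$
\int_J\frac{\tau\,dv}{\pi(v^2+\tau^2)}\ge\frac\kappa\tau,\qquad\kappa=\min\Big\{1,\frac{3}{4\pi\|\rho\|_\infty(1+M^2)}\Big\}.
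$$

For a bounded analytic function on a half-plane, the logarithm of the modulus is at most the Poisson integral of its boundary values [G, Ch. II]. Apply this to $(h-h_0)/2$, whose modulus is at most $1$ everywhere and at most $\varepsilon$ on $J$. We obtain

$$
|h(-\mathrm i\tau)-h_0|\le2\varepsilon^{\kappa/\tau},\qquad\tau\ge1.
$$

Using this at $1$ and at $\tau$ gives

$$
|h(-\mathrm i)-h(-\mathrm i\tau)|\le4\varepsilon^{\kappa/\tau}.\tag{5.5}
$$

**Step 4: little is absorbed at the wall.** For $\operatorname{Im}\zeta\ge0$ we have $|e^{\mathrm i\zeta}-1|\le|\zeta|$. Also $\|(S-\mathrm i\tau)^{-1}\|\le1/\tau$. Since $G_{\Lambda^-}(x,x)$ is real, it follows that

$$
|h(-\mathrm i\tau)|\ge1-\min\{1,\|\psi\|^2/\tau\}.
$$

Now put $\xi=(S-\mathrm i)^{-1}\psi$. Then $\operatorname{Im}\langle\psi,(S-\mathrm i)^{-1}\psi\rangle=\|\xi\|^2$, so

$$
|h(-\mathrm i)|\le\mathbb E_>e^{-\|\xi\|^2}.
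$$

Combining these two bounds with (5.5),

$$
\mathbb E_>\big(1-e^{-\|\xi\|^2}\big)\le\min\{1,\|\psi\|^2/\tau\}+4\varepsilon^{\kappa/\tau}.
$$

Take expectations. For the first term use $\min\{1,\alpha\}\le\alpha^{s/2}$ and (5.4). For the second use Jensen's inequality. With the choice $\tau=(\log m)^{1/2}$ this gives

$$
\mathbb E\big(1-e^{-\|\xi\|^2}\big)\le C\tau^{-1/8}+4m^{-\kappa/(2\tau)}\le C(\log m)^{-1/16}.
$$

Put $\theta=(\log m)^{-1/32}\le1$. Since $1-e^{-\theta}\ge\theta/2$, Markov's inequality yields

$$
\mathbb P(\|\xi\|^2>\theta)\le C\theta.\tag{5.6}
$$

**Step 5: little is transmitted.** Substitute $\psi=(S-\mathrm i)\xi$ in (5.3):

$$
G_\Lambda(x,y)=\langle\chi,\xi\rangle-(v+\mathrm i)\langle\chi,(S+v)^{-1}\xi\rangle.
$$

Since $S,\chi,\xi$ do not depend on $v$, (2.2) gives

$$
\mathbb E\big[|G_\Lambda(x,y)|^s\,\big|\,V\text{ outside }\{a\}\big]\le C\|\chi\|^s\|\xi\|^s.
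$$

On the event $\|\xi\|^2\le\theta$, which does not depend on $v$, use this bound and (5.4). On the complementary event use (2.3) and (5.6). We get
$$\mathbb E|G_\Lambda(x,y)|^s\le C\theta^{1/8}+C\theta^{1/2},$$
which proves (5.1).

Finally, let $(x,y)$ be any $L$-separated pair. If $x$ or $y$ has diameter at least $L/4$, then Split gives the bound $f(L/4)$. Otherwise one configuration lies entirely to the left of the other, with at least $L/2-1$ sites between them. Then (5.1) applies for large $L$, after exchanging $x$ and $y$ if necessary. Hence $b(L)\to0$. ∎

## 6. From Green functions to localization

Here $d$ is arbitrary. The first lemma excludes resonances between configurations that are far apart in $d_S$.

Shifting the potential on a set where the two configurations have different particle numbers is Chulaevsky's idea (see [C1]). We replace his hypothesis on the conditional law of this shift by a count of the roots of a determinant.

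**Lemma 6.1.** *Let $\ell\ge1$ and $d_S(x,y)>4N\ell$. Let $D\subset B_\ell(x)$ and $D'\subset B_\ell(y)$ be nonempty. Then for every $\theta>0$,*

$$
\mathbb P\big(\operatorname{dist}(\operatorname{spec}H_D,\operatorname{spec}H_{D'})\le\theta\big)\le C\ell^C\theta.
$$

*Proof.* Join two of the $2N$ labelled points $x_1,\dots,x_N,y_1,\dots,y_N$ if they are within distance $2\ell$. If every component contained equally many $x$'s and $y$'s, we would have $d_S(x,y)<4N\ell$. So in some component the two counts differ by an integer $k\ne0$.

Let $Z$ be the set of sites within distance $\ell$ of that component. For $u\in D$, we have $u_j\in Z$ exactly when $x_j$ belongs to the component. The analogous statement holds for $D'$.

Fix $V$ outside $Z$, and consider the matrix
$$K=H_D\otimes1-1\otimes H_{D'}$$
of size $q=|D||D'|$. It depends affinely on $(V(a))_{a\in Z}\in\mathbb R^Z$, so its ordered eigenvalues $\lambda_1,\dots,\lambda_q$ are Lipschitz functions of these variables. The event in question is that $|\lambda_i|\le\theta$ for some $i$.

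Adding $\tau$ to every $V(a)$, $a\in Z$, adds $k\tau$ to every $\lambda_i$. By Rademacher's theorem, $\sum_{a\in Z}\partial_a\lambda_i=k$ almost everywhere, where $\partial_a=\partial/\partial V(a)$. Since $|k|\ge1$, almost everywhere

$$
1_{\{|\lambda_i|\le\theta\}}\le\sum_{a\in Z}1_{\{|\lambda_i|\le\theta\}}\,|\partial_a\lambda_i|.\tag{6.1}
$$

Fix all variables except $v=V(a)$. The function $v\mapsto\det(K-\lambda)$ is a polynomial of degree at most $q$. It can vanish identically only if $\lambda$ is one of the finitely many eigenvalues of $K$ at $v=0$. The area formula for Lipschitz functions of one variable therefore gives

$$
\int1_{\{|\lambda_i|\le\theta\}}|\partial_a\lambda_i|\,dv=\int_{-\theta}^\theta\#\{v:\lambda_i(v)=\lambda\}\,d\lambda\le2\theta q.
$$

Take expectations in (6.1) and sum over $i$. The probability is at most $2\|\rho\|_\infty|Z|q^2\theta\le C\ell^C\theta$. ∎

The rest of this section adapts known arguments. The passage from one energy to all energies follows [ETV, C2]. The correlator bound follows [GK, C1], and the eigenfunction bound follows [DK].

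Let $I=[-E_0,E_0]$ with $E_0=2dN+NM+N^2w_0$. This interval contains the spectra of $H$ and of all its restrictions.

Let $\Lambda$ be a box or $\mathbb Z^{dN}$, and put $B(z)=\Lambda\cap B_\ell(z)$ for an integer $\ell$. Given $c_1>0$, call $z\in\Lambda$ *$(E,\ell)$-good* if $E\notin\operatorname{spec}H_{B(z)}$ and

$$
\sum_{(u,u')\in\partial_\Lambda B(z)}|G_{B(z)}(z,u;E)|\le e^{-c_1\ell^\gamma}.
$$

By (2.1), if $H_\Lambda\psi=E\psi$ and $z$ is $(E,\ell)$-good, then

$$
|\psi(z)|\le e^{-c_1\ell^\gamma}\max_{\Lambda\cap B_{\ell+1}(z)}|\psi|.\tag{6.2}
$$

**Lemma 6.2.** *Assume $\mathrm{Loc}(N,\gamma)$. There is $c_1>0$ such that the following holds for large $\ell$ and all $x,y\in\Lambda$ with $d_S(x,y)>4N\ell$. Outside an event of probability at most $e^{-c_1\ell^\gamma}$, for every $E\in I$ at least one of $x,y$ is $(E,\ell)$-good.*

*Proof.* Let $c_0$ be the decay constant in $\mathrm{Loc}(N,\gamma)$, and put $\theta=e^{-c_0\ell^\gamma/5}$. For $z\in\{x,y\}$ and $u\in B(z)$ with $|u-z|=\ell$, the integral

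$$
\int_{-E_0-1}^{E_0+1}|G_{B(z)}(z,u;E)|^s\,dE
$$

has expectation at most $C\theta^5$. By Markov's inequality and Lemma 6.1, the following both hold outside an event of probability $C\ell^C\theta$:

- all these integrals are at most $\theta^4$;
- the spectra of $H_{B(x)}$ and $H_{B(y)}$ are more than $4\theta$ apart.

Given $E\in I$, we can then choose $z\in\{x,y\}$ with $\operatorname{dist}(E,\operatorname{spec}H_{B(z)})\ge2\theta$. On $[E-\theta,E+\theta]$ the energy derivative of $G_{B(z)}(z,u;\cdot)$ is bounded by $\theta^{-2}$.

Suppose that $|G_{B(z)}(z,u;E)|>2\theta$. Then this modulus exceeds $\theta$ on $[E-\theta^3,E+\theta^3]$, so the integral is at least $2\theta^{3+s}>\theta^4$. This is a contradiction.

The boundary sum for $z$ is therefore at most $C\ell^C\theta$. For large $\ell$ we may take $c_1=c_0/6$. ∎

**Proposition 6.3.** *$\mathrm{Loc}(N,\gamma)$ implies complete localization with exponent $\gamma$.*

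*Proof.* **Correlators.** First let $\Lambda$ be a box, and let $P_E$ be the eigenprojections of $H_\Lambda$. Then $Q_\Lambda(x,y)=\sum_E|P_E(x,y)|\le1$, so we may assume that $d_S(x,y)$ is large. Put $\ell=\lfloor d_S(x,y)/(5N)\rfloor$, and work outside the exceptional event of Lemma 6.2.

For each eigenvalue $E$, apply (6.2) either to $P_E\delta_y$ at $x$ or to $P_E\delta_x$ at $y$. Summing over $E$,

$$
Q_\Lambda(x,y)\le e^{-c_1\ell^\gamma}\Big(\sum_{z\in\Lambda\cap B_{\ell+1}(x)}Q_\Lambda(z,y)+\sum_{z\in\Lambda\cap B_{\ell+1}(y)}Q_\Lambda(x,z)\Big)\le C\ell^{dN}e^{-c_1\ell^\gamma}.
$$

On the exceptional event use $Q_\Lambda\le1$. This proves (1.1) for boxes.

The correlator is the total variation of the spectral measure associated with $\delta_x,\delta_y$. As boxes increase to $\mathbb Z^{dN}$, these measures converge weakly, because they are supported in $I$ and each moment is eventually constant. Lower semicontinuity of total variation and Fatou's lemma give (1.1) on $\mathbb Z^{dN}$.

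**Spectral type.** From now on $\Lambda=\mathbb Z^{dN}$. Since $d_S(x,y)\ge|y|-|x|$, (1.1) shows that almost surely $\sum_yQ_\Lambda(x,y)^2<\infty$ for every $x$. Hence

$$
\lim_{R\to\infty}\ \sup_\tau\sum_{|y|>R}|\langle\delta_y,e^{-\mathrm i\tau H}\delta_x\rangle|^2=0.
$$

By the RAGE theorem [CFKS], every $\delta_x$ lies in the pure point subspace.

**Eigenfunctions.** For large integers $R$ put $\ell=\lceil(\log R)^{2/\gamma}\rceil$. Apply Lemma 6.2 to all pairs $x,z$ with $|x|\le R/4$ and $R/2\le|z|\le2R$. The total exceptional probability is at most $CR^Ce^{-c_1(\log R)^2}$, which is summable in $R$. By Borel–Cantelli, almost surely the conclusion of the lemma holds for all these pairs and all large $R$.

Let $H\psi=E\psi$ with $\|\psi\|=1$, and choose $x$ with $\psi(x)\ne0$. By (6.2), $x$ is not $(E,\ell)$-good when $R$ is large. So every $z$ with $R/2\le|z|\le2R$ is $(E,\ell)$-good.

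Starting from any $y$ with $|y|=R$, we can iterate (6.2) $\lfloor R/(2\ell+2)\rfloor$ times. This gives $|\psi(y)|\le\exp(-cR\ell^{\gamma-1})$ for large $R$, which is (1.2). ∎

## 7. Proofs of the theorems

Put $\gamma_1=1$. For $N\ge2$, put $\gamma_N=1$ if $w$ decays exponentially, and otherwise
$$\gamma_N=\gamma_{N-1}\min\Big\{\frac14,\frac p{96dN}\Big\}.$$

By Proposition 6.3 it suffices to prove $\mathrm{Loc}(N,\gamma_N)$, which we do by induction on $N$. At each stage $\mathrm{Split}(N,\gamma_N)$ is available. For $N=1$ this is Lemma 2.1. For $N\ge2$ it follows from the induction hypothesis and Proposition 3.1.

**Proof of Theorem A.** Proposition 5.1 gives $b(L)\to0$. Proposition 4.2(b) then gives $\mathrm{Loc}(N,\gamma_N)$. ∎

**Proof of Theorem B(a).** We include in the induction hypothesis that the constants in Loc are uniform over all sufficiently small $t$ and all $w$ obeying the given decay bound. Then $f$, $C_2$ and $L_*$ are uniform as well.

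For $x\ne y$, apply (2.1) with $D=\{x\}$. Cauchy–Schwarz and Lemma 2.1 give $\mathbb E|G_\Lambda(x,y)|^s\le Ct^s$. Hence $\beta(L_*)\le\frac12$ for sufficiently small $t$. Proposition 4.2(a), with $L_0=L_*$, gives $\mathrm{Loc}(N,\gamma_N)$ with uniform constants. ∎

**Proof of Theorem B(b).** The case $N=1$ is the assumption. We include in the induction hypothesis that the constants are uniform over all $w$ which obey the given decay bound and have sufficiently small supremum norm. Again $f$, $C_2$ and $L_*$ are then uniform.

Let $(x,y)$ be $L$-separated, with $L\ge3$. Put $\ell=\lfloor L/3\rfloor$ and $B=\Lambda\cap B_\ell(x)$, so that $y\notin B$. Write $B=B^1\times\dots\times B^N$ with one-particle boxes $B^j$, and let $G^0_B$ be the resolvent without interaction. Expanding in products of one-particle eigenprojections,

$$
|G^0_B(x,u)|\le\|G^0_B\|\prod_jQ_{B^j}(x_j,u_j).
$$

All the one-particle correlators in this product are at most one. If $|u-x|=\ell$, one of them has expectation at most $Ce^{-c\ell}$, by Proposition 6.3 for one particle. Cauchy–Schwarz and Lemma 2.1(b) then give $\mathbb E|G^0_B(x,u)|^s\le C|B|e^{-c\ell}$. By (2.5) and (2.4),

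$$
b(L)\le CL^C\big(e^{-cL}+(\sup|w|)^{s/3}\big).
$$

Choose first $L_0\ge L_*$ large, and then $\sup|w|$ small, so that $\beta(L_0)\le\frac12$. Proposition 4.2(a) gives $\mathrm{Loc}(N,\gamma_N)$ with uniform constants. ∎
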